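# The Complexity of Independent Reinforcement Learning in Discounted Markov Games

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the complexity of radically uncoupled learning in discounted general-sum Markov games with three or more players. Fix the discount factor and the number of players, and let $N$ bound both the size of the game and the inverse accuracy. We give an algorithm with which independent learners reach a coarse correlated equilibrium, against all history-dependent deviations, in $N^{O(\log\log N)}$ episodes and time. It works under full feedback, and under trajectory feedback with no reachability assumption. We then show that every quasi-polynomial-time method, even a centralized one, needs $N^{\Omega(\log\log N)}$ episodes unless $\mathsf{PPAD}$ is solvable in quasi-polynomial time. This lower bound uses the recent PCP theorem for $\mathsf{PPAD}$. The best earlier upper bound was $N^{O(\log N)}$, and earlier lower bounds were polynomial in $N$.

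## 1 Introduction

Multi-agent reinforcement learning asks how self-interested agents can learn to act in an environment that they all influence. Its basic model is the Markov game [Sha53], in which the joint action determines the costs and the next state. We consider *independent*, or *radically uncoupled*, learners. Each picks a Markov policy for every episode from its own feedback, with no messages and no shared random bits. The goal is small regret against every history-dependent deviation, which makes the average play a coarse correlated equilibrium (CCE). We address the following question:

> *How many episodes do computationally bounded independent learners need in a general-sum Markov game with a fixed discount factor?*

In normal-form games polynomially many rounds suffice, since every player can run a no-regret algorithm [FS97]. In a Markov game the average play is a mixture of product policies indexed by the episode. A deviator can infer this index from the first actions it sees and exploit it afterwards. Algorithms with shared randomness avoid the problem by drawing a fresh common signal at each step [JLWY21, DGZ23]. Without such a signal, the problem is $\mathsf{PPAD}$-hard when the horizon is part of the input [FGK23].

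A fixed discount factor makes the effective horizon logarithmic, so that hardness result does not apply. Let $N$ bound the size of the game and $1/\varepsilon$, where $\varepsilon$ is the accuracy. Yorulmaz, Aydın and Başar [YAB26] gave a radically uncoupled algorithm that uses $N^{O(\log N)}$ episodes. Under the exponential time hypothesis for $\mathsf{PPAD}$, they also showed that for each $C$ there is a $C'$ such that $n^C$ episodes cannot efficiently give accuracy $n^{-C'}$ in games of size $n$. Since $C'$ grows linearly with $C$, this lower bound is polynomial in $1/\varepsilon$ and leaves room for a polynomial-time algorithm. They posed the exact complexity as an open problem.

For three or more players, the answer is $N^{\Theta(\log\log N)}$. The paper makes three contributions.

1. In Section 3 we treat games with horizon $H$, $m$ players and at most $A$ actions each. A deterministic radically uncoupled algorithm reaches an $\varepsilon$-CCE in
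$$(2H/\varepsilon)^{O(\log 2H)}\,\bigl(m\log(2AH/\varepsilon)\bigr)^{O(H)}$$
episodes (Theorem 1). The exponent of $1/\varepsilon$ in [YAB26] is $H+1/3$. Partial feedback costs only a polynomial factor and needs no reachability condition (Theorem 2).

2. In Section 4 we deduce the bound $N^{O(\log\log N/(1-\gamma))}$ for discount factor $\gamma$ (Corollary 1).

3. In Section 5 we prove the matching lower bound $N^{\Omega(\log\log N/\log(1/\gamma))}$ for three players, unless $\mathsf{PPAD}$ has quasi-polynomial algorithms. We also show that every polynomial bound on the number of episodes is $\mathsf{PPAD}$-hard to achieve at the single accuracy $1/N$ (Theorem 4).

Both bounds come from one quantity, the information that a single step of play reveals about the episode index. A suitable no-regret algorithm reveals only $O(\log\log N)$ bits per step. In the hard games, every efficiently computable equilibrium reveals $\Omega(\log\log N)$ bits per step. There are $\Theta(\log N)$ relevant steps.

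## 2 Preliminaries and Notations

### 2.1 Notations

We write $[n]=\{1,\dots,n\}$ and $\operatorname{sm}(v)(a)=e^{v(a)}/\sum_b e^{v(b)}$. Logarithms are natural unless a base is shown. Mutual information, relative entropy and total variation distance are $I(\cdot\,;\cdot)$, $\mathrm{KL}$ and $\mathrm{TV}$. *Quasi-polynomial* means $\exp((\log n)^{O(1)})$.

### 2.2 Finite-horizon Markov games

A game has $m\ge2$ players, horizon $H$, and disjoint layers $S_1,\dots,S_{H+1}$ with $S$ states in total. Player $i$ has an action set $A_i$ with $|A_i|\le A$, where $A\ge2$. Play starts at $s_1$. At $s\in S_h$, a joint action $\mathbf a$ costs player $i$ the amount $\ell^i_h(s,\mathbf a)\in[0,1]$, and the next state has law $P_h(\cdot\mid s,\mathbf a)$.

A *general* policy may depend on all past states and joint actions. A *Markov* policy depends only on the current layer and state. For a product Markov profile $\pi$, let $V^{i,\pi}_h(s)$ be the expected cost of player $i$ from $s\in S_h$ onward. Let $Q^{i,\pi}_h(s,a)$ be the same cost when that player first plays $a$. The total cost is $V^{i,\pi}$, and $\mu\odot\pi^{-i}$ is the profile in which player $i$ switches to $\mu$.

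**Definition 1 (Sparse CCE).** Product Markov profiles $\pi_1,\dots,\pi_T$ with probability weights $w_t$ form a *$T$-sparse $\varepsilon$-CCE* if, for every player $i$ and general policy $\mu$,
$$\sum_t w_t\bigl[V^{i,\pi_t}-V^{i,\mu\odot\pi_t^{-i}}\bigr]\le\varepsilon .$$

With uniform weights, this says that every player has regret at most $\varepsilon T$. Our upper bounds use uniform weights. Our lower bound allows any weights.

**Definition 2 (Feedback).** Under *full feedback*, player $i$ sees all values $Q_h^{i,\pi_t}(s,a)$ after episode $t$. Under *partial feedback*, it sees only the visited states and its own actions and costs. An algorithm is *radically uncoupled* if each player uses only its own feedback and action set, the state sets, and numerical parameters such as $m,A,H,\varepsilon$.

### 2.3 Discounted and truncated Markov games

A discounted game has one state set, stationary costs and transitions, and objective $\mathbb E\sum_{h\ge1}\gamma^{h-1}\ell^i(s_h,\mathbf a_h)$. Markov policies may depend on $h$, and Definition 1 is unchanged. As in [YAB26], the *size* of the game is the largest of the number of states, the number of actions, and the bit length of an entry.

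The *$L$-step truncation* is the finite-horizon game with costs $\gamma^{h-1}\ell^i$ for $h\le L$. The omitted cost lies in $[0,\gamma^L/(1-\gamma)]$. Hence an $\varepsilon$-CCE of the truncation, continued by uniform play, is an $(\varepsilon+\gamma^L/(1-\gamma))$-CCE of the discounted game [YAB26, Theorem 3].

## 3 Main Algorithm and Results for Episodic Markov Games

### 3.1 Episodic Markov games under full feedback

Each player will build, at every state $s\in S_h$, a list of mixed actions $x^i_{h,k}(\cdot\mid s)$, $k\in[K]$. For a word $\omega\in[K]^H$, let $\pi[\omega]$ be the profile in which everyone uses entry $\omega_h$ at layer $h$. If the lists are learned by backward induction, a uniformly random word gives an approximate CCE. However, there are $K^H$ words, and $K$ is polynomial in $1/\varepsilon$. Two design choices let us use far fewer words.

The first is a no-regret algorithm whose actions say little about the round in which they were played.

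**Definition 3 (Width).** A list $(x_k^1,\dots,x_k^m)_{k\in[K]}$ of mixed-action profiles has *width at most $W$* if, for every $J\subseteq[m]$,
$$\sum_{b\in\prod_{j\in J}A_j}\ \max_{k}\ \prod_{j\in J}x_k^j(b_j)\le W .$$

This is the Shtarkov sum of the list [Sht87]. To keep it small, we add to Hedge [FS97] a bounded term $u$ that follows recent gains. The *anchor* $p$ below changes only when $u$ is clipped, and each such change lowers the regret bound.

> **Algorithm 1: Hedge with hysteresis.** Input: $K\ge16\log A$ and $\theta\in(0,1/8]$.
>
> Set $\eta=\frac12\sqrt{(\log A)/K}$, $R=u=0\in\mathbb R^{A_i}$ and $\Lambda=0$. For $k=1,\dots,K$:
> 1. Play $x_k=\operatorname{sm}(R+u)$, and put $p_k=\operatorname{sm}(R-u)$.
> 2. Receive $\ell_k\in[0,1]^{A_i}$, and put $r(a)=\eta(\langle x_k,\ell_k\rangle-\ell_k(a))$.
> 3. Set $R\leftarrow R+r$ and $u\leftarrow\operatorname{clip}_{[-\theta,\theta]}(u+r)$. Then add $\|\operatorname{sm}(R-u)-p_k\|_1$ to $\Lambda$.
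> 4. If $\Lambda\ge24\theta^{-1}\log A$, reset $R,u,\Lambda$ to zero and halve $\eta$.

**Proposition 1.** *On every loss sequence, Algorithm 1 has regret at most $4\sqrt{K\log A}$. If $m$ players run it with $\theta=1/(8m)$ on arbitrary losses, their joint list has width at most*
$$W=\lceil400\,m^2\log A\,\log_2K\rceil. \tag{1}$$

The second design choice is a fixed *schedule* $\Omega$ of words that no deviator can distinguish from uniformly random words. It is the expander generator of Impagliazzo, Nisan and Wigderson [INW94], with its error measured relative to the width.

**Lemma 1.** *Let $K$ be a power of $4$, $W\ge1$ and $\xi\in(0,1)$. There is an explicit list $\Omega$ of words, depending only on $K,H,W,\xi$, with*
$$|\Omega|\le K\,W^{O(H)}(2H/\xi)^{O(\log 2H)}$$
*and the following property. Suppose the joint list at every state has width at most $W$. Then replacing a uniform $\omega\in[K]^H$ by a uniform $\omega\in\Omega$ changes the mean of $V_h^{i,\pi[\omega]}(s)$ by at most $H\xi$, for all $i,h,s$. The same holds for $V^{i,\mu\odot\pi[\omega]^{-i}}$, for every general policy $\mu$.*

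> **Algorithm 2: Scheduled backward learning (player $i$).**
>
> Set $\xi=\varepsilon/(28H^2)$ and $\theta=1/(8m)$. Let $K$ be the least power of $4$ that is at least $16\xi^{-2}\log A$. Take $W$ from (1) and $\Omega$ from Lemma 1. Start a copy of Algorithm 1 at each state.
>
> *Learning phase.* For $h=H,\dots,1$ and $k=1,\dots,K$:
> 1. For $s\in S_h$, let $x^i_{h,k}(\cdot\mid s)$ be the current output of the copy at $s$.
> 2. Play one episode for each $\omega\in\Omega$. Act uniformly before layer $h$, use $x^i_{h,k}$ at layer $h$, and use $x^i_{h',\omega_{h'}}$ at each layer $h'>h$.
> 3. For $s\in S_h$, average the observed vectors $Q^i_h(s,\cdot)$ over these episodes. Give the average, divided by $H$, to the copy at $s$.
>
> *Replay phase.* Make $\lceil2H^2K/\varepsilon\rceil$ passes through $\Omega$, playing $\pi^i[\omega]$ at the word $\omega$.

The choice of policies is deterministic, and the players are synchronized only by the episode counter.

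**Theorem 1.** *If all players run Algorithm 2, then each has regret at most $\varepsilon T$ against general policies over the whole run, which has*
$$T\le(2H/\varepsilon)^{O(\log 2H)}\bigl(m\log(2AH/\varepsilon)\bigr)^{O(H)}$$
*episodes. Here $\varepsilon\in(0,1]$ and the implied constants are absolute.*

*Proof outline.* Proposition 1 bounds the width of every list, so Lemma 1 applies. The averages in step 3 are therefore close to the $Q$-values under uniformly random words. The regret bound makes the mixture over all words an approximate CCE, and Lemma 1 transfers this to $\Omega$. The replay phase outweighs the learning phase. Appendix B gives the full proof. ∎

### 3.2 Episodic Markov games under partial feedback

We handle exploration with known states, as in [KS02, DGZ23]. The players maintain a set $\mathcal K$ of nonterminal states. For each $s\in\mathcal K$ they have a product Markov profile $\rho_s$ that reaches $s$, and each player stores its own component. Let $G_{\mathcal K}$ be the game in which every state outside $\mathcal K$ has zero cost and leads to a cost-free sink.

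> **Algorithm 3: Scheduled backward learning with exploration.**
>
> Set $\kappa=\varepsilon/(12SH)$, $\zeta=\xi/(2m)$ and $\mathcal K=\emptyset$. The batch length $B$ and the total length $T$ are given in Appendix C.
> 1. Run the learning phase of Algorithm 2 afresh for $G_{\mathcal K}$. When it calls for an episode with profile $\pi$ while learning layer $h$, play instead $B$ episodes for each $s\in\mathcal K\cap S_h$. In these, follow $\rho_s$ before layer $h$, use $(1-\zeta)\pi^i_h+\zeta\,\mathrm{Unif}(A_i)$ at layer $h$, and then follow $\pi$. Estimate $Q^i_h(s,a)$ by the mean cost from layer $h$ until play leaves $\mathcal K$, over the episodes with $(s_h,a_h^i)=(s,a)$. Use $0$ if there are none or if $s\notin\mathcal K$.
> 2. Play $\pi[\omega]$ for $B$ episodes, for each $\omega\in\Omega$. If some nonterminal $s\notin\mathcal K$ is visited at least $2\kappa B$ times under some $\omega$, take the first such pair, add $s$ to $\mathcal K$, set $\rho_s=\pi[\omega]$, and return to step 1.
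> 3. Otherwise, cycle through the profiles $\pi[\omega]$, $\omega\in\Omega$, until episode $T$.

All players see the same states, so they make the same decision in step 2 without communicating.

**Theorem 2.** *In every finite-horizon game, if all players run Algorithm 3, then with probability at least $1-\delta$ each has regret at most $\varepsilon T$ against general policies. Here $T$ is at most the bound in Theorem 1 times $\operatorname{poly}(m,S,A,H,1/\varepsilon,\log(1/\delta))$.*

*Proof outline.* Step 1 simulates full feedback in $G_{\mathcal K}$. When step 2 finds no new state, the learned profiles rarely leave $\mathcal K$, so their costs in $G_{\mathcal K}$ are nearly their true costs. The true cost of a deviation is at least its cost in $G_{\mathcal K}$. See Appendix C. ∎

## 4 Approximating Equilibria of Discounted Markov Games

**Corollary 1.** *Let $\varepsilon\le(1-\gamma)/2$. Under full feedback, radically uncoupled learners reach an $\varepsilon$-CCE of any $\gamma$-discounted game in*
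$$\bigl(m\log(A/\varepsilon)\bigr)^{O\left(\log(1/\varepsilon)/(1-\gamma)\right)}$$
*episodes. Partial feedback costs a further factor $\operatorname{poly}(m,S,A,1/\varepsilon,\log(1/\delta))$. In particular, for fixed $m$ and $\delta$, games of size at most $N$ are solved to accuracy $1/N$ in $N^{O(\log\log N/(1-\gamma))}$ episodes and time.*

*Proof.* Apply Theorem 1 or 2 with accuracy $\varepsilon/2$ to the truncation of length
$$L=\left\lceil\frac{\log\bigl(2/((1-\gamma)\varepsilon)\bigr)}{\log(1/\gamma)}\right\rceil\le\frac{4\log(1/\varepsilon)}{1-\gamma}.$$
Since $L\le\varepsilon^{-O(1)}$, the first factor in Theorem 1 is $(2L)^{O(\log(1/\varepsilon))}$. Since $2L\le8e^{1/(1-\gamma)}\log(1/\varepsilon)$, both factors are within the stated bound. For fixed $m$, an episode can be processed, and simulated from the game table, in polynomial time. ∎

The corresponding bound in [YAB26] is $(m\log A/\varepsilon)^{O(\log(1/\varepsilon))}$ for fixed $\gamma$. Corollary 1 moves $1/\varepsilon$ inside the logarithm in the base.

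## 5 Computational Lower Bound for Discounted Markov Games

A learning algorithm can be simulated from the game table, and its $T$ profiles form a $T$-sparse CCE. As in [FGK23, YAB26], it therefore suffices to prove hardness of a centralized search problem.

**Definition 4.** In $\mathsf{SparseCCE}_\gamma(T)$, the input is an integer $N$, in unary, and a three-player $\gamma$-discounted game of size at most $N$. The output is a $T(N)$-sparse $(1/N)$-CCE.

We reduce from generalized circuits. Such a circuit has nodes with values in $[0,1]$. Each gate has one output and at most two inputs, and each node is the output of at most one gate. A gate is *$\epsilon$-satisfied* under the following conditions.

- A constant, scaling, copy, truncated addition or truncated subtraction gate has output within $\epsilon$ of the correct value. Constants and scaling factors lie in $[0,1]$.
- A comparison gate with inputs $y,y'$ has output at least $1-\epsilon$ if $y<y'-\epsilon$, and at most $\epsilon$ if $y>y'+\epsilon$.
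- An AND, OR or NOT gate has the correct output whenever its inputs determine one, where values at most $\epsilon$ mean false and values at least $1-\epsilon$ mean true.

**Theorem 3 (PCP for $\mathsf{PPAD}$; conjectured in [BPR16], proved in [OAI26]).** *There are constants $\epsilon_0\in(0,1/10)$ and $\delta_0\in(0,1)$ for which the following problem is $\mathsf{PPAD}$-hard under deterministic polynomial-time reductions: given a generalized circuit, find an assignment that $\epsilon_0$-satisfies a $1-\delta_0$ fraction of its gates.*

We call such an assignment a *solution*. Theorem 3 is taken from a recent preprint and is the only hardness result we use. Our reduction from finding solutions does not depend on it.

The main step is a one-shot game in which correlation helps very little unless it reveals much information. In this game we use payoffs in place of costs.

**Proposition 2.** *There is a constant $\alpha>0$ with the following property. From a generalized circuit of encoding length $n$ and an integer $D\ge1$, one can build a three-player normal-form game with payoffs $U_i$ and an integer $M$ such that $U_1+U_2+U_3=0$ and $|U_i|\le5M$. The construction time, the number of actions and $M$ are at most $\exp\bigl(O(D^2\log n)+2^{O(D)}\bigr)$.*

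*Suppose that the actions $a_j,a_l$ of the two opponents of player $i$ are independent given a finitely valued random variable $t$. Put $I=I(t;a_j,a_l)$. Then:*

1. *Player $i$ has an action with expected payoff at least $-5\sqrt{I/D}$.*
2. *If $i=3$, then either that player has an action with expected payoff at least $\alpha-5\sqrt{I/D}$, or a fixed algorithm $\mathsf{Decode}$ finds a solution. The input of $\mathsf{Decode}$ is the circuit, the game and the marginal laws of $a_1,a_2$, and it runs in deterministic polynomial time.*

The proof is in Appendix D. It builds on a recent construction of Chen, Daskalakis, Farina, Golowich and Platanos [CDFGP26], who encode a repeated game in normal form and enforce the encoding by side bets. They obtain hardness of $\exp((\log N)^a)$-sparse CCEs of three-player normal-form games, for every $a<1$. Such a sparsity bound does not multiply across layers, since the product would contradict Corollary 1. Information does add across layers, which is why Proposition 2 is stated in terms of $I$.

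**Theorem 4.** *There is an absolute constant $c>0$ such that, for every rational $\gamma\in(0,1)$:*

*(a) If $\mathsf{SparseCCE}_\gamma\bigl(N^{c\log\log N/\log(1/\gamma)}\bigr)$ has a quasi-polynomial-time algorithm, then so does every problem in $\mathsf{PPAD}$. This holds for deterministic algorithms and also for randomized ones.*

*(b) For every constant $C>0$, $\mathsf{SparseCCE}_\gamma(N^C)$ is $\mathsf{PPAD}$-hard under randomized polynomial-time reductions.*

*Proof.* Take the game of Proposition 2, with $D$ chosen below. Let $N_0$ be the largest of $n$, the number of actions, $\lceil120M/\alpha\rceil$, and the bit lengths of the numbers $U_i(\mathbf a)/(10M)$. Put
$$N=N_0^2,\qquad H=\lceil\log N_0/\log(1/\gamma)\rceil .$$

The Markov game moves through states $1,\dots,H$ regardless of the actions, and then stays in a cost-free state. As in [YAB26], we rescale to cancel the discount: at state $h$, player $i$ has cost $\gamma^{H-h}\bigl(\frac12-\frac{U_i}{10M}\bigr)$. For large $n$ this game has size at most $N$. The discounted cost of player $i$ is
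$$\gamma^{H-1}\Bigl(\frac H2-\frac1{10M}\,\mathbb E\sum_{h\le H}U_i(\mathbf a_h)\Bigr).$$

Consider a $T$-sparse $(1/N)$-CCE with
$$\log T\le(\alpha/60)^2HD. \tag{2}$$
Let $\mathrm{Dev}_i$ be the largest value of $\mathbb E\sum_hU_i(\mathbf a_h)$ that player $i$ can obtain by deviating. The payoffs without deviations sum to zero, and $\gamma^{1-H}\le N_0$. Hence
$$\sum_i\mathrm{Dev}_i\le30M\gamma^{1-H}/N\le\alpha/4 . \tag{3}$$

Let $t$ be the random index of the mixture. The policies are Markov and the state sequence is fixed, so a deviation does not affect the opponents' actions. Given $t$, these actions are independent across players and layers.

At layer $h$, let player $i$ condition on the opponents' earlier actions and play a best response. Proposition 2 applies to this conditional law. Let $I_{i,h}$ be the mutual information, under that law, between $t$ and the opponents' actions at layer $h$. By the chain rule, $\sum_h\mathbb E I_{i,h}$ is at most the entropy of $t$, hence at most $\log T$. By concavity,
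$$\sum_h\mathbb E\sqrt{I_{i,h}}\le\sqrt{H\log T}.$$

Choose $h$ uniformly and sample the earlier actions of players 1 and 2. Let $p$ be the probability that $\mathsf{Decode}$ succeeds on the resulting conditional laws of their next actions. Proposition 2 and (2) give
$$\sum_i\mathrm{Dev}_i\ge\alpha H(1-p)-15\sqrt{H(\log T)/D}\ge\alpha H\,(3/4-p).$$
With (3), this gives $p\ge1/2$. So we find a solution in randomized polynomial time. We can also find one deterministically, by trying all of the at most $HN^{2H}$ histories.

For (a), take $D=\lceil\log\log n\rceil$. Then $\log N\le(\log n)^{O(1)}$, so the whole reduction is quasi-polynomial in $n$, and $D=\Omega(\log\log N)$. As $H\ge\log N/(2\log(1/\gamma))$, condition (2) holds for a small absolute $c$.

For (b), take a constant $D\ge2C(60/\alpha)^2\log(1/\gamma)$. Then $N$ is polynomial in $n$, and (2) holds for $T=N^C$. ∎

Adding players with one action extends Theorem 4 to every $m\ge3$. Also $\log(1/\gamma)\le2(1-\gamma)$ for $\gamma\ge1/2$. Together with Corollary 1, this gives the characterization.

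**Corollary 2.** *Assume that $\mathsf{PPAD}$ is not solvable in randomized quasi-polynomial time. Fix $m\ge3$ and a rational $\gamma\in(0,1)$. In games of size at most $N$, the number of episodes that quasi-polynomial-time independent learners need to reach a $(1/N)$-CCE is $N^{\Theta(\log\log N)}$, under either feedback model. The same is true of the time needed to list a sparse $(1/N)$-CCE centrally. For $\gamma\ge1/2$, the exponent is $\Theta(\log\log N/(1-\gamma))$ with absolute constants.*

## 6 Conclusion

With three or more players, independent learning in discounted Markov games has complexity $N^{\Theta(\log\log N)}$, assuming that $\mathsf{PPAD}$ has no quasi-polynomial algorithms. Learners who see only their own trajectories match a centralized algorithm for sparse CCEs, up to the constant in the exponent.

Two questions remain. Our upper bound covers two players, but our lower bound needs a third, so we do not know whether the two-player problem is solvable in polynomial time. Our algorithms also learn first and then replay. It would be interesting to reach the same bound with dynamics that update all layers at once.

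## Appendix A: Related Work

The algorithm of [YAB26] separates the layers by time scales, at a cost polynomial in $1/\varepsilon$ per layer. Backward induction with a fresh common index at each layer, together with exploration by stored policies, is used in [DGZ23]. Algorithms 2 and 3 replace that common randomness by a fixed schedule, and Proposition 1 keeps the schedule short. Negative regret was used to pay for restarts, in a different setting, in [HZC22].

Sparse CCEs were introduced as a route to learning lower bounds in [FGK23], and the method was extended to extensive-form games in [AKSZ24, PR24]. These works use the kibitzer of [BCI+10], a third player who is paid for pointing out profitable deviations. Its Bayesian version is from [PR24]. Charging secret correlation to entropy goes back to work on repeated games [NO00, GT07].

Appendix D shares three ingredients with [CDFGP26]: actions that encode parts of a strategy in the repeated kibitzer game, audits that enforce causality, and a change of measure. Their analysis bounds a density ratio by the sparsity. To work with mutual information, we let an action contain complete contingent plans, let it contain several of them (as in fortification [Mos14]), and add a matching transfer. The quadratic costs in Appendix D.1 follow the imitation idea of [MT05].

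## Appendix B: Convergence Analysis of Algorithms 1 and 2

### B.1 Proof of Proposition 1

Throughout, $|r(a)|\le\eta\le1/8$. Define
$$\Phi=\sum_ae^{R(a)}\cosh u(a)=\tfrac12\sum_a\bigl(e^{R(a)+u(a)}+e^{R(a)-u(a)}\bigr).$$

**One round.** Use primes for the values after step 3, and put $\tilde u=u+r$. By the choice of $x_k$, we have $\sum_ae^{R(a)+u(a)}r(a)=0$. Since $e^{2r}\le1+2r+4r^2$,
$$\sum_ae^{R'(a)}\cosh\tilde u(a)\le\Phi+2\eta^2\sum_ae^{R(a)+u(a)}\le(1+4\eta^2)\Phi .$$
Outside $[-\theta,\theta]$, the slope of $\cosh$ is at least $\theta$ in absolute value. So, with $Z=\sum_ae^{R'(a)}|\tilde u(a)-u'(a)|$,
$$\Phi'+\theta Z\le(1+4\eta^2)\Phi .$$

The unnormalized anchors before and after the step are $v=e^{R'-\tilde u}$ and $v'=e^{R'-u'}$. Since $|\tilde u|\le1/4$ and $|u'|\le1/8$,
$$\|v'-v\|_1\le e^{1/4}Z,\qquad \|v'\|_1\ge e^{-1/8}\Phi'/\cosh(1/8).$$
The increment $\Delta$ of $\Lambda$ therefore satisfies $\Delta\le2\|v'-v\|_1/\|v'\|_1\le3Z/\Phi'$. Thus $\Phi'(1+\theta\Delta/3)\le(1+4\eta^2)\Phi$. As $\log(1+y)\ge3y/4$ on $[0,1/12]$,
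$$\log\Phi'\le\log\Phi+4\eta^2-\theta\Delta/4 .$$

**Regret.** Call the rounds between resets an *epoch*. At the start of an epoch, $\Phi\le A$. At its end, $R(a)$ is $\eta$ times the regret against $a$ during the epoch. Since $4\eta^2K\le\log A$,
$$R(a)\le\log\Phi\le2\log A-\theta\Lambda/4 . \tag{4}$$
An epoch that ends in a reset thus has regret at most $-4(\log A)/\eta$. A final unfinished epoch has regret at most $2(\log A)/\eta$.

If there is no reset, the total regret is at most $4\sqrt{K\log A}$. Otherwise, the last completed epoch has twice the step size of the unfinished one and cancels its regret. The total is then at most zero.

**Width.** The regret of an epoch is at least $-K$. So an epoch can end in a reset only if $\eta\ge4(\log A)/K$, and there are at most $\log_2K$ epochs. During an epoch, including the jump at its reset, the anchor travels at most $24\theta^{-1}\log A+2$. Hence
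$$\sum_k\|p_{k+1}-p_k\|_1\le25\,\theta^{-1}\log A\,\log_2K .$$
Also $x_k\le e^{4\theta}p_k$ coordinatewise, since the two exponents differ by $2u$.

Now let $\theta=1/(8m)$, and write $x_k^J,p_k^J$ for the products over the players in $J$. The $\ell_1$ distance between product distributions is at most the sum of the distances between their factors. Therefore
$$\sum_b\max_kx_k^J(b)\le e^{1/2}\Bigl(1+\sum_k\|p^J_{k+1}-p^J_k\|_1\Bigr)\le e^{1/2}\bigl(1+200m^2\log A\log_2K\bigr)\le W. \qquad∎$$

Exact real arithmetic is not needed. An error $\nu$ in each increment adds $O(K\nu)$ to (4), and $\eta\ge1/K$ throughout. So $O(\log(mAK))$ bits of precision suffice, with only a change of constants.

### B.2 Proof of Lemma 1

**Construction.** On any square number of vertices there is an explicit 8-regular multigraph whose nontrivial eigenvalues are at most $5\sqrt2$ in absolute value (Margulis, Gabber and Galil; see [HLW06, Theorem 8.2]). For $\lambda\in(0,1)$, some even power of it has degree at most $64\lambda^{-17}$ and normalized nontrivial eigenvalues at most $\lambda$ in absolute value. For a uniform directed edge $(\omega,\omega')$ of that power and nonnegative functions $f,g$, this gives
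$$\bigl|\mathbb E f(\omega)g(\omega')-\mathbb Ef\,\mathbb Eg\bigr|\le\lambda\max f\max g . \tag{5}$$

Let $r=\lceil\log_2H\rceil$ and $\Omega_0=[K]$. For $0\le d<r$, place such a graph on $\Omega_d$, with
$$\lambda_d=\xi\,2^{-r}W^{-2^{d+1}}.$$
Let $\Omega_{d+1}$ list the concatenations $\omega\omega'$ over its directed edges. Every list size is a power of $4$, hence a square. Let $\Omega$ be $\Omega_r$ with each word cut to length $H$. Then $|\Omega|\le K\prod_{d<r}64\lambda_d^{-17}$, which is the claimed bound.

**Error.** Fix $J\subseteq[m]$ and a starting layer $h_0$. Give each layer in $[2^r]\setminus\{h_0,\dots,H\}$ a single dummy state and action. Consider a block $C=\{h,\dots,h'\}$ of layers and a real function $f$ of $(s_h,b_h,\dots,s_{h'},b_{h'})$, where the $b$'s are joint actions of $J$. Put
$$\|f\|=\max_{s_h}\sum_{b_h}\cdots\max_{s_{h'}}\sum_{b_{h'}}|f| .$$
This norm is monotone in $|f|$, and $\|f\otimes g\|=\|f\|\,\|g\|$ for adjacent blocks.

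For a word $\omega$ on $C$, let
$$f_\omega=\prod_{h\in C}x^J_{h,\omega_h}(b_h\mid s_h),\qquad \bar f_C=\prod_{h\in C}\max_kx^J_{h,k}(b_h\mid s_h).$$
Then $\|f_\omega\|=1$, $f_\omega\le\bar f_C$ and $\|\bar f_C\|\le W^{|C|}$.

For $|C|=2^d$, let $F_C$ and $F_C^*$ be the means of $f_\omega$ over $\Omega_d$ and over all words. Let $\epsilon_d$ be the largest value of $\|F_C-F^*_C\|$ over such blocks. It is zero for $d=0$. If $C$ has halves $C',C''$ of length $2^d$, then (5), applied at each argument, gives
$$|F_C-F_{C'}\otimes F_{C''}|\le\lambda_d\bar f_C .$$
Since $F_C^*=F^*_{C'}\otimes F^*_{C''}$ and all these means have norm at most one, $\epsilon_{d+1}\le2\epsilon_d+\xi2^{-r}$. Hence $\epsilon_r\le\xi$.

For a deviation $\mu$, take $J=[m]\setminus\{i\}$ and $h_0=1$, and let $F,F^*$ be the means for the full block. Under the two mixtures, a trajectory has probability $F$ or $F^*$ times the same product of transition probabilities and probabilities of $\mu$. Sum the absolute differences from the last layer backward, and bound each average over the deviator's action and the next state by a maximum over the next state. The two trajectory laws are then within $\|F-F^*\|\le\xi$ in $\ell_1$. Total costs lie in $[0,H]$, so the values differ by at most $H\xi$. For $V_h^{i,\pi[\omega]}(s)$, argue in the same way with $J=[m]$ and $h_0=h$. ∎

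### B.3 Proof of Theorem 1

We allow inexact feedback, for use in Appendix C.

**Lemma 2.** *Suppose that each $Q$-value used in the learning phase lies in $[0,H]$ and is within $H\xi$ of its true value. Then the uniform mixture of $\pi[\omega]$, $\omega\in\Omega$, is an $(\varepsilon/4)$-CCE.*

*Proof.* Fix $i$. Let $\bar V_h(s)$ be the mean of $V_h^{i,\pi[\omega]}(s)$ over all $\omega\in[K]^H$, and put
$$\bar Q_{h,k}(s,a)=\mathbb E_{\mathbf a_{-i}\sim x^{-i}_{h,k}(\cdot\mid s)}\bigl[\ell^i_h(s,a,\mathbf a_{-i})+\mathbb E_{s'\sim P_h(\cdot\mid s,a,\mathbf a_{-i})}\bar V_{h+1}(s')\bigr].$$
The letters of a uniform word are independent, so
$$\bar V_h(s)=\frac1K\sum_k\langle x^i_{h,k}(\cdot\mid s),\bar Q_{h,k}(s,\cdot)\rangle .$$

All lists have width at most $W$ by Proposition 1. By Lemma 1 at layer $h+1$, the average formed in step 3 is within $2H\xi$ of $\bar Q_{h,k}(s,\cdot)$. The mean regret on these averages is at most $4H\sqrt{(\log A)/K}\le H\xi$. Hence, for all $h,s,a$,
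$$\frac1K\sum_k\bar Q_{h,k}(s,a)\ge\bar V_h(s)-5H\xi . \tag{6}$$

Let player $i$ deviate to any general policy, with $\omega$ uniform in $[K]^H$. The letter $\omega_h$ is independent of the history at layer $h$ and of the deviator's action there. So the left side of (6) is the conditional mean of $\ell^i_h+\bar V_{h+1}(s_{h+1})$. Summing over $h$, the deviation costs at least $\bar V_1(s_1)-5H^2\xi$. Passing to $\Omega$ changes each of the two costs by at most $H\xi$. The gain is thus at most $7H^2\xi=\varepsilon/4$. ∎

The learning phase has $HK|\Omega|$ episodes, so it contributes regret at most $H^2K|\Omega|\le\varepsilon T/2$. By Lemma 2, the replay phase contributes at most $\varepsilon T/4$. Finally, $T=(HK+\lceil2H^2K/\varepsilon\rceil)|\Omega|$ and $K=O(H^4\varepsilon^{-2}\log A)$. The bound on $T$ follows from (1) and Lemma 1. ∎

## Appendix C: Convergence Analysis of Algorithm 3

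*Proof of Theorem 2.* Steps 1 and 2 run at most $S+1$ times. In total they estimate at most $n_{\rm est}=(S+1)S(mAK+1)|\Omega|$ $Q$-values and visit probabilities. Set
$$B=\left\lceil\frac{8A\log(3n_{\rm est}/\delta)}{\kappa^2\zeta\xi^2}\right\rceil,\qquad T_0=(S+1)(SK+1)|\Omega|B,\qquad T=\left\lceil\frac{4HT_0}{\varepsilon}\right\rceil .$$
Then $T$ has the claimed size, and at most $T_0$ episodes precede step 3.

Call a visit frequency *accurate* if it is within $\kappa$ of its mean. Call a $Q$-estimate accurate if it is within $H\xi$ of the true value in $G_{\mathcal K}$. Consider a batch of $B$ episodes, and suppose all earlier estimates were accurate. Then each $\rho_s$ reaches $s$ with probability at least $\kappa$. Given the past, the episodes of the batch are independent and identically distributed.

- By Hoeffding's inequality, a frequency is inaccurate with probability at most $2e^{-2B\kappa^2}$.
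- In a batch for $s$, the pair $(s,a)$ occurs with probability at least $\kappa\zeta/A$ per episode. By Chernoff's bound, it occurs at least $B\kappa\zeta/(2A)$ times except with probability $e^{-B\kappa\zeta/(8A)}$. In that case the sample mean is within $H\xi/2$ of its expectation except with probability $2e^{-B\kappa\zeta\xi^2/(4A)}$. The opponents' exploration shifts that expectation by at most $m\zeta H=H\xi/2$.

So each estimate in the batch is inaccurate with probability at most $\delta/n_{\rm est}$. By a union bound, all estimates are accurate with probability at least $1-\delta$. Assume this event.

By Lemma 2, the final mixture is an $(\varepsilon/4)$-CCE of $G_{\mathcal K}$. Step 2 found no new state, so each $\pi[\omega]$ visits each nonterminal state outside $\mathcal K$ with probability at most $3\kappa$. Its true cost thus exceeds its cost in $G_{\mathcal K}$ by at most $3\kappa SH=\varepsilon/4$. For a deviation, the cost incurred before play leaves $\mathcal K$ equals its cost in $G_{\mathcal K}$, and the remaining cost is nonnegative. So the mixture is an $(\varepsilon/2)$-CCE of the true game.

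The complete passes in step 3 therefore contribute regret at most $\varepsilon T/2$. There are at most $2T_0$ other episodes, and they contribute at most $2HT_0\le\varepsilon T/2$. ∎

## Appendix D: Proofs for the Computational Lower Bound

### D.1 A three-player Bayesian game

Write $v_0(g)$ for the output of gate $g$ and $v_1(g),v_2(g)$ for its inputs. Fill any missing input with the output node. Each gate has a function $\varphi_g:[0,1]^2\to[0,1]$ that is $(1/\epsilon_0)$-Lipschitz in $\ell_1$, such that $g$ is $\epsilon_0$-satisfied whenever
$$|x_{v_0}-\varphi_g(x_{v_1},x_{v_2})|\le\epsilon_0 .$$
For an arithmetic gate, use its operation. For a comparison, use $\operatorname{clip}_{[0,1]}\bigl(\frac12+\frac{y'-y}{2\epsilon_0}\bigr)$. For a Boolean gate, apply $y\mapsto\operatorname{clip}_{[0,1]}(3y-1)$ to the inputs, and then take the minimum, maximum or complement.

Fix an integer $n_0$ with $\alpha:=n_0^{-2}\le\delta_0\epsilon_0^4/108$. The set of *answers* is $\Sigma=\{0,1/n_0,\dots,1\}^2$. The set $E$ of *situations* consists of the triples $e=(g,r,j)$ with $g$ a gate, $r\in\{0,1,2\}$ and $j\in\{1,2\}$. A uniform situation is drawn, and player $i$ sees only its *question*:
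$$q_1(e)=v_r(g),\qquad q_2(e)=g,\qquad q_3(e)=(j,q_j(e)).$$
A strategy maps questions to distributions on $\Sigma$. Let $y$ be the first coordinate of player 1's answer, and let $z=(z_1,z_2)$ be player 2's answer. Define
$$(f_1,f_2)=\begin{cases}\bigl((y-\varphi_g(z))^2,\ 0\bigr)&\text{if }r=0,\\ \bigl(0,\ (z_r-y)^2\bigr)&\text{if }r\ne0.\end{cases}$$
Player $j$ pays player 3 the amount by which $f_j$ decreases when player 3's answer replaces player $j$'s answer. This defines payoffs $u_i\in[-1,1]$ that sum to zero.

**Lemma 3.** *Against independent strategies of the other two, every player can obtain expected payoff at least $0$. If player 3 cannot obtain $\alpha$, then a solution can be computed in polynomial time from player 1's strategy.*

*Proof.* Player $j\in\{1,2\}$ obtains $0$ by answering $q$ with the distribution that player 3 uses at $(j,q)$. Player 3 obtains $0$ by copying in the other direction.

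Let $x_v$ be the mean of $y$ at question $v$. The best payoff of player 3 is the average over gates of $\Delta_g/6$. Here $\Delta_g$ is the sum, over $r=0,1,2$, of the largest possible decrease in the relevant expected squared error at $g$. This uses that a node is the output of at most one gate. Comparing with the grid points nearest to the means gives
$$\Delta_g\ge\bigl(x_{v_0}-\mathbb E\varphi_g(z)\bigr)^2+\mathbb E(z_1-x_{v_1})^2+\mathbb E(z_2-x_{v_2})^2-3\alpha .$$
By the Lipschitz property and Cauchy–Schwarz,
$$\bigl(x_{v_0}-\varphi_g(x_{v_1},x_{v_2})\bigr)^2\le3\epsilon_0^{-2}(\Delta_g+3\alpha).$$
If the average of $\Delta_g$ is below $6\alpha$, then the left side has average at most $27\alpha/\epsilon_0^2\le\delta_0\epsilon_0^2/4$. By Markov's inequality, all but a $\delta_0$ fraction of the gates have error at most $\epsilon_0/2$. So $x$ is a solution, even after rounding to a sufficiently large constant number of bits. ∎

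### D.2 The normal-form game

**Cards and hands.** Consider $D$ rounds of the Bayesian game, with situations $\mathbf e=(e^1,\dots,e^D)$. A *plan* is a sequence $\phi=(\phi^1,\dots,\phi^D)$ of maps $\phi^d:(\Sigma^3)^{d-1}\to\Sigma$. Three plans determine answer triples $b^1,\dots,b^D$ by $b_i^d=\phi_i^d(b^{<d})$. Put
$$G_i(\mathbf e,\phi_1,\phi_2,\phi_3)=\frac1D\sum_{d}u_i(e^d,b^d)\in[-1,1].$$

A *card* is a pair $(\mathbf e,\phi)$, and a *hand* is a sequence of $D$ cards. Let $X=|E|^D$. Given three hands, draw a uniform card $(\mathbf e_i,\phi_i)$ from each. For $\{i,j,l\}=\{1,2,3\}$, define
$$\Psi_i=\mathbb E\Bigl[X^2\mathbf 1\{\mathbf e_1=\mathbf e_2=\mathbf e_3\}\,G_i(\mathbf e_1,\phi_1,\phi_2,\phi_3)+X\mathbf 1\{\mathbf e_j=\mathbf e_l\}-\tfrac X2\bigl(\mathbf 1\{\mathbf e_i=\mathbf e_j\}+\mathbf 1\{\mathbf e_i=\mathbf e_l\}\bigr)\Bigr]. \tag{7}$$
Then $\sum_i\Psi_i=0$ and $|\Psi_i|\le2X^2$. The terms after the first form the matching transfer. It ensures that two opponents cannot hurt player $i$ by matching each other unusually often.

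**Honest laws.** Write a hand of player $i$ as a string, card after card, with each card in the order
$$q_i(e^1),\ \phi^1,\ e^1,\ q_i(e^2),\ \phi^2,\ e^2,\ \dots,\ q_i(e^D),\ \phi^D,\ e^D .$$
Call the questions and situations *chance letters*. If a prefix $\sigma$ is followed by a chance letter, let $\rho(\cdot\mid\sigma)$ be the natural law of that letter. For a question, this is the law of $q_i(e)$ with $e$ uniform. For a situation, it is uniform among the situations consistent with the preceding question.

A law on hands is *honest* if each chance letter has conditional law $\rho(\cdot\mid\sigma)$ given its whole prefix $\sigma$. Under an honest law, all $D^2$ situations are independent and uniform.

**Audits.** An *audit* of player $i$ is a function of its hand of the form
$$\pm\bigl(\mathbf 1\{\text{the string starts with }\sigma c\}-\rho(c\mid\sigma)\,\mathbf 1\{\text{the string starts with }\sigma\}\bigr),$$
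where $c$ is a possible chance letter after $\sigma$. Audits take values in $[-1,1]$ and have mean zero under every honest law. There are at most $Y$ of them, where $Y$ is $4D^2$ times the number of hands.

**The game.** An action of player $i$ consists of a hand $\mathsf h_i$ and an audit $\beta_{ij}$ of each opponent $j$. With $M=4X^2Y$, the payoffs are
$$U_i=\Psi_i+M\sum_{j\ne i}\bigl(\beta_{ij}(\mathsf h_j)-\beta_{ji}(\mathsf h_i)\bigr).$$
They sum to zero, and $|U_i|\le5M$. The logarithm of the number of hands is at most $D^2\log|E|+D|\Sigma|^{3D}\log|\Sigma|$. This gives the size bounds in Proposition 2.

### D.3 Proof of Proposition 2

We give player $i$ a mixed action, independent of $(t,a_j,a_l)$, with the required payoff. Some pure action then does at least as well.

**Step 1: we may assume that the opponents' hands have honest marginal laws.** From the marginal law of $\mathsf h_j$, form an honest law as follows. Keep the conditional laws of the plan letters, using the uniform law after prefixes of probability zero. Use $\rho$ for the chance letters.

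Couple the two laws letter by letter. They can first differ only at a chance letter, so their total variation distance $d_j$ satisfies
$$d_j\le\tfrac12\sum_{\sigma,c}\bigl|\Pr[\sigma c]-\rho(c\mid\sigma)\Pr[\sigma]\bigr|\le Y\max_\beta\mathbb E\beta(\mathsf h_j).$$

Player $i$ chooses the best audit of each opponent and earns at least $4X^2(d_j+d_l)$ from them. Its own hand will have an honest law, so the opponents' audits cost it nothing in expectation.

Now pass $\mathsf h_j$ and $\mathsf h_l$ independently through maximal couplings with their honest laws. This changes $\mathbb E\Psi_i$ by at most $4X^2(d_j+d_l)$, which the audits cover. The new hands are still independent given $t$. By data processing, each has mutual information at most $I$ with $t$. It therefore suffices to bound $\mathbb E\Psi_i$ for the new hands.

**Step 2: a strategy against uncorrelated opponents.** Let $(\mathbf e_j,\phi_j)$ be the random card of player $j$. By honesty, $\mathbf e_j$ is uniform, and there are probability kernels $P_j^d$ with
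$$\Pr[\phi_j=\phi\mid\mathbf e_j=\mathbf e]=\prod_dP_j^d\bigl(\phi^d\mid e^{<d},\phi^{<d},q_j(e^d)\bigr). \tag{8}$$
The same holds for player $l$. Let $\mathbb Q$ be the law under which $\mathbf e$ is uniform and, given $\mathbf e$, the plans $\phi_j,\phi_l$ are independent with the laws (8).

Consider a public history $\tau=(e^{<d},b^{<d})$. For a question $q$, let $y_j^\tau(\cdot\mid q)$ be the $\mathbb Q$-law of $\phi_j^d(b^{<d})$ given $e^{<d}$, given $q_j(e^d)=q$, and given the event
$$\phi_j^{d'}(b^{<d'})=b_j^{d'}\quad\text{for all }d'<d. \tag{9}$$
Use the uniform law if the condition has probability zero. Then $y_j^\tau$ is a strategy in the Bayesian game, and it depends only on the marginal law of $a_j$.

The algorithm $\mathsf{Decode}$ computes $y_1^\tau$ for every $\tau$, forms the assignment of Lemma 3, and checks it. The number of histories is polynomial in the number of hands. Put $v=\alpha$ if $i=3$ and $\mathsf{Decode}$ fails, and put $v=0$ otherwise. By Lemma 3, for each $\tau$ player $i$ has a pure strategy with payoff at least $v$ against $(y_j^\tau,y_l^\tau)$.

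These strategies define a plan $\phi_i(\mathbf e)$ whose $d$-th map depends only on $e^{<d}$ and $q_i(e^d)$. The hand of player $i$ consists of $D$ independent cards $(\mathbf e,\phi_i(\mathbf e))$ with $\mathbf e$ uniform. Its law is honest. From now on write
$$G=G(\mathbf e,\phi_j,\phi_l)$$
for the value of $G_i$ when player $i$ uses $\phi_i(\mathbf e)$.

Given $e^{<d}$, the event that play produces $b^{<d}$ is the intersection of the events (9) for the three players. The event for player $i$ is determined by $e^{<d}$. So under $\mathbb Q$, the opponents' earlier plan letters remain independent given $\tau$. By (8), the next situation is uniform, and the opponents answer independently according to $y_j^\tau$ and $y_l^\tau$.

Each round thus has conditional expected payoff at least $v$. Hoeffding's lemma gives $\mathbb E_{\mathbb Q}\,e^{\lambda(v-G)}\le e^{\lambda^2/(2D)}$ for all $\lambda>0$. Apply the inequality $\mathbb E_{\mathbb P}f\le\mathrm{KL}(\mathbb P\|\mathbb Q)+\log\mathbb E_{\mathbb Q}e^f$ and optimize over $\lambda$. Every law $\mathbb P$ of $(\mathbf e,\phi_j,\phi_l)$ then satisfies
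$$\mathbb E_{\mathbb P}G\ge v-\sqrt{2\,\mathrm{KL}(\mathbb P\|\mathbb Q)/D}. \tag{10}$$

**Step 3: the actual opponents.** Let $\mathbf e$ be uniform and independent of $t$, and define the density
$$\nu_j(t,\mathbf e)=X\Pr[\mathbf e_j=\mathbf e\mid t].$$
Define $\nu_l$ in the same way. Let $\mathbb P_{t,\mathbf e}$ be the product of the law of $\phi_j$ given $(t,\mathbf e_j=\mathbf e)$ and the law of $\phi_l$ given $(t,\mathbf e_l=\mathbf e)$. It is needed only where $\nu_j\nu_l>0$.

Since $\mathbf e_i$ is uniform and independent of the opponents, (7) gives
$$\mathbb E\Psi_i=\mathbb E_{t,\mathbf e}\bigl[\nu_j\nu_l\,\mathbb E_{\mathbb P_{t,\mathbf e}}(1+G)\bigr]-1 .$$
Put $\chi=\min(1,\nu_j)\min(1,\nu_l)$. Define $\mathbb P$ by drawing $(t,\mathbf e)$, and then drawing the plans from $\mathbb P_{t,\mathbf e}$ with probability $\chi$ and from $\mathbb Q(\cdot\mid\mathbf e)$ otherwise. Since $\nu_j\nu_l\ge\chi$ and $0\le1+G\le2$,
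$$\mathbb E\Psi_i\ge\mathbb E_{\mathbb P}G-2\,\mathbb E(1-\chi). \tag{11}$$

Relative entropy is convex and additive over products, and $\chi\le\min(\nu_j,\nu_l)$. Hence
$$\mathrm{KL}(\mathbb P\|\mathbb Q)\le\mathbb E_{t,\mathbf e}\bigl[\chi\,\mathrm{KL}\bigl(\mathbb P_{t,\mathbf e}\,\|\,\mathbb Q(\cdot\mid\mathbf e)\bigr)\bigr]\le I(t;\phi_j\mid\mathbf e_j)+I(t;\phi_l\mid\mathbf e_l)\le2I. \tag{12}$$

The $D$ situation sequences in an honest hand are independent, so their mutual informations with $t$ sum to at most $I$. A uniformly chosen one therefore has $I(t;\mathbf e_j)\le I/D$. By Pinsker's inequality,
$$\mathbb E(1-\nu_j)^+=\mathrm{TV}\bigl(\mathrm{Law}(t,\mathbf e_j),\mathrm{Law}(t,\mathbf e)\bigr)\le\sqrt{I/(2D)}.$$
The same holds for player $l$, and $1-\chi\le(1-\nu_j)^++(1-\nu_l)^+$. Combining this with (10), (11) and (12),
$$\mathbb E\Psi_i\ge v-2\sqrt{I/D}-4\sqrt{I/(2D)}\ge v-5\sqrt{I/D}.$$
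This proves both parts of Proposition 2. ∎
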